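\documentclass[10pt,reqno]{amsart}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Lp}{\mathrm L}
\newcommand{\K}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\q}{\mathsf q}
\newcommand{\e}{\mathsf e}
\newcommand{\dd}{\mathrm d}
\newcommand{\Fp}{\mathcal F_{\mathrm{pow}}}
\newcommand{\Fl}{\mathcal F_{\mathrm{Lip}}}
\newcommand{\Fd}{\mathcal F_{\mathrm{diff}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}

\title[Entanglement of fermions at a junction]{Logarithmic entanglement laws for fermions at a junction: the local quench and the effective central charge}
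\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Entanglement entropy, local quench, scattering matrix, sine kernel}
\subjclass[2020]{Primary 47B35, 47A40; Secondary 47B10, 81P42, 82C10}

\begin{document}

\begin{abstract}
Two ideal Fermi gases, each in its ground state at the Fermi energy $\mu$, are put in contact at time zero. We prove that their entanglement entropy at time $t$ is $\frac13\sum_jc(T_j)\ln(t)+o(\ln(t))$, where the $T_j$ are the transmission eigenvalues of the junction at $\mu$ and $c$ is the effective central charge of Eisler and Peschel. This holds for every trace-class coupling and almost every $\mu$, with no assumption on the spectral type of the two systems. For the ground state of an arbitrary bounded block Jacobi matrix, restricted to $\{-L,\dots,L\}$ and cut in the middle, we obtain $\frac16\sum_jc(T_j)\ln(L)+o(\ln(L))$ for almost every $\mu$. For a chain with a scatterer of finite range both remainders are bounded at every energy inside the band. This proves predictions of Calabrese and Cardy and of Eisler and Peschel. For junctions with smooth scattering data we also determine the crossover to linear growth when the two Fermi energies differ and, in the absence of singular spectrum, we show that the remainder for equal Fermi energies converges. The proofs rest on sine-kernel asymptotics on a global scale, similar to those that Pfeiffer and Spitzer used for vanishing magnetic fields.
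\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

The entanglement entropy (EE) of an ideal Fermi gas in its ground state exceeds the area law by a logarithmic factor. In dimension one this goes back to the work of Landau and Widom \cite{LW,Widom} on the sine kernel. The formula in higher dimensions was proposed by Gioev and Klich \cite{GK} and proved by Leschke, Sobolev and Spitzer \cite{LSS}. It persists for a periodic potential on the line \cite{PfSo}, for compactly supported potentials \cite{MS} and for slowly varying ones \cite{MZ}. In all these cases a particle crosses the boundary of the region without being scattered there.

A scatterer on the boundary changes the coefficient, as Peschel \cite{Peschel} observed numerically in 2005. Following a calculation of Sakai and Satoh \cite{SS} for conformal interfaces, Eisler and Peschel \cite{EP10} derived an \emph{effective central charge} $c(T)$, which depends only on the transmission probability $T$ at the Fermi energy. Calabrese, Mintchev and Vicari \cite{CMV} found the same function for scale-invariant junctions of wires, and Ossipov \cite{Ossipov} for general scatterers. A recent numerical test is in \cite{Vahedi}.

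The time-dependent version of the problem is called a local quench. Two separate ground states are joined at time zero. Calabrese and Cardy \cite{CC} predicted in 2007 from conformal field theory that the EE then grows like $\frac13\ln(t)$, see also \cite{EP07}. Klich and Levitov \cite{KL} obtained this law for a quantum point contact with instantaneous scattering. With a defect, the factor $c(T)$ is expected to appear again \cite{ISL,EP12}. For defects with energy-independent transmission there are exact relations that reduce either problem to one without a defect \cite{CMV,EP12}. To our knowledge, no proof has been given for an energy-dependent scatterer, and none for the quench, even on the homogeneous chain.

Several rigorous results come close. The EE after a quench in a chain grows at most linearly \cite{EO}, and the statistics of the transferred charge is given by a Fredholm determinant \cite{ABGK}. Pushnitski \cite{Pu} discovered that the scattering matrix determines the essential spectrum of the difference of two Fermi projections. Frank and Pushnitski \cite{FP} computed the logarithmic spectral density of a smoothed version of this difference by means of a Hankel operator, and the infinite-volume part of our ground-state argument is closely related to their theorem. Similar asymptotics at almost every energy occur in the orthogonality catastrophe \cite{GKMO}.

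We now describe the setting. A \emph{junction} consists of two self-adjoint operators $H_0$ and $H$ on a separable Hilbert space $\mathcal H$, both bounded below, and an orthogonal projection $Q$ that commutes with $H_0$. We require that one of the differences
\begin{equation}\label{junction}
H-H_0\,,\qquad (H+a)^{-k}-(H_0+a)^{-k}\,,\qquad e^{-H}-e^{-H_0}
\end{equation}
is trace class, with $k\in\mathbb N$ and $a$ large in the second case. The projections $Q$ and $Q^\perp\coloneqq1-Q$ describe the two subsystems. The localised Fermi projection at time $t$ is
\begin{equation}
D(t)\coloneqq Qe^{-itH}P_0e^{itH}Q\,,\qquad P_0\coloneqq1(H_0\le\mu)\,,
\end{equation}
and the EE is $\tr h(D(t))$ with $h(\lambda)\coloneqq-\lambda\ln(\lambda)-(1-\lambda)\ln(1-\lambda)$.

The basic example is the chain
\begin{equation}\label{chain}
(H\psi)(x)=-a_x\psi(x+1)-a_{x-1}\psi(x-1)+v_x\psi(x)\,,\qquad a_x>0\,,\quad v_x\in\R\,,
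\end{equation}
on $\ell^2(\Z)$, with $Q=1_{\{x\ge1\}}$ and $H_0=QHQ+Q^\perp HQ^\perp$. Here we also consider the restriction $H_L$ of $H$ to $\{-L,\dots,L\}$ and its localised ground state
\begin{equation}\label{DL}
D_L\coloneqq Q\,1(H_L\le\mu)\,Q\,.
\end{equation}

Our test functions $f$ are continuous on $[0,1]$ with $f(\lambda)=f(1-\lambda)$ and $f(0)=0$. We write them as $f(\lambda)=g(\sqrt{\lambda(1-\lambda)})$ and define
\begin{equation}
\mathsf I(\phi)\coloneqq\frac1{4\pi^2}\int_0^1\frac{\phi(\lambda)}{\lambda(1-\lambda)}\,\dd\lambda\,,\qquad
\mathsf I_T(f)\coloneqq\mathsf I\big(\lambda\mapsto g(\sqrt{T\lambda(1-\lambda)})\big)\,.
\end{equation}
The effective central charge is $c(T)\coloneqq12\,\mathsf I_T(h)$, so that $c(0)=0$ and $c(1)=1$. The integral was evaluated in \cite{EP10}. With $s=\sqrt T$,
\[
c(T)=-\frac6{\pi^2}\sum_\pm(1\pm s)\big[\ln(1\pm s)\ln(s)+\mathrm{Li}_2(\mp s)\big]\,.
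\]
For the chain, the predictions read as follows.

\begin{conjecture}[\cite{CC,EP10,EP12}]\label{conj}
Let $a_x=1$ and $v_x=0$ for all but finitely many $x$, let $|\mu|<2$, and let $T$ be the transmission probability at $\mu$. Then, as $t\to\infty$ and $L\to\infty$,
\[
\tr h(D(t))=\frac{c(T)}3\ln(t)+\OO(1)\,,\qquad\tr h(D_L)=\frac{c(T)}6\ln(L)+\OO(1)\,.
\]
\end{conjecture}

We prove this conjecture and extend it. The first main result, Theorem~\ref{thm quench}, gives the quench law for every junction and almost every $\mu$, with $c(T)$ replaced by a sum over transmission eigenvalues. The subsystems may be disordered, of any dimension and of any spectral type. The second main result, Theorem~\ref{thm static}, is the ground-state law for all bounded block Jacobi matrices. The third one concerns junctions with smooth scattering data and has two parts. Theorem~\ref{thm constant} shows that the remainder in the quench law converges if there is no singular spectrum. Theorem~\ref{thm bias} treats Fermi energies that differ by a bias $b$, uniformly in $b$, and shows a crossover at $bt=1$. Conjecture~\ref{conj} is deduced in Appendix~\ref{sec examples}.

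The strategy has parallels in the work of Pfeiffer and Spitzer \cite{PS} on the Landau Hamiltonian in a vanishing magnetic field. They show that a certain kernel, written in the right variable, is close to the sine kernel over a whole range of scales that grows with the inverse field strength. The Landau--Widom theorem then produces the logarithm, and errors for higher polynomials are dominated by the error for the quadratic one. In our problem the right variable is the energy, and time takes the place of the inverse field strength. We show that, near the Fermi energy, $e^{itH}Qe^{-itH}-Q$ acts as the sine kernel times a fixed matrix on all energy scales between $1/t$ and $1$. We do this in trace norm, which gives access to the entropy itself and to bounded remainders. The obstacle for general junctions is that a wave packet might come back after a very long time. We exclude this by a scale-invariant form of Rosenblum's estimate, see \cite[Section XI.3]{RS}.

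What remains open is listed in Appendix~\ref{sec conclusion}.

\subsection{Notation and classes of test functions}

We write $\|\cdot\|_p$ for the Schatten (quasi-)norms and recall that $\|\cdot\|_p^p$ is subadditive for $p\le1$. In an equation between operators, $\OO(1)$ refers to the trace norm. Scalar products are linear in the second argument. Unless stated otherwise, constants may depend on the junction and on $\mu$, but not on $t$, $L$, $b$ or the energy scales $y$ and $\eta$ used below.

The function $g$ is always the one attached to $f$. We use three classes $\Fp\supset\Fl\supset\Fd$, defined as follows:
\begin{itemize}
\item $f\in\Fp$ if $|g(s)|\le Cs^\gamma$ for some $\gamma>0$;
\item $f\in\Fl$ if $g$ has a finite Lipschitz constant $\Lip(g)$;
\item $f\in\Fd$ if $g\in\mathsf C^1([0,1/2])$ and $g'(0)=0$.
\end{itemize}
A Lipschitz function $g$ is tacitly extended to $[0,\infty)$. The function $h$ belongs to $\Fd$. The R\'enyi function $(1-\alpha)^{-1}\ln(\lambda^\alpha+(1-\lambda)^\alpha)$ belongs to $\Fd$ for $\alpha>1/2$, to $\Fl$ for $\alpha=1/2$ and to $\Fp$ for all $\alpha>0$. For $f\in\Fd$, the function $g$ is a $\mathsf C^1$-limit of linear combinations of the powers $s^{2m}$, $m\in\mathbb N$.

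For orthogonal projections $P$ and $Q$ we have $QPQ-(QPQ)^2=|Q^\perp PQ|^2$ and $[P,Q]=Q^\perp PQ-QPQ^\perp$. Hence $\tr f(QPQ)=\frac12\tr g(|[P,Q]|)$. In particular,
\begin{equation}\label{to commutator}
\tr f(D(t))=\tfrac12\tr g(|[P_0,Q(t)]|)\,,\qquad Q(t)\coloneqq e^{itH}Qe^{-itH}\,.
\end{equation}
The singular values of compact operators satisfy $\sum_k|s_k(X)-s_k(Y)|\le\|X-Y\|_1$, see \cite[Chapter 1]{Simon}. Therefore,
\begin{equation}\label{Mirsky}
\big|\tr g(|X|)-\tr g(|Y|)\big|\le\Lip(g)\,\|X-Y\|_1\,.
\end{equation}

\subsection{Reduction to a trace-class coupling, the energy representation}\label{sec reduction}

If $A-A_0$ is trace class and $w'$ has an integrable Fourier transform, then $w(A)-w(A_0)$ is trace class. This follows from $\|e^{isA}-e^{isA_0}\|_1\le|s|\,\|A-A_0\|_1$.

Suppose that the second or third difference in \eqref{junction} is trace class, and fix an integer $\mu_0>\mu$. Choose a smooth $\phi$ with $\phi'>0$ that is the identity below $\mu_0$ and an affine function of $(E+a)^{-k}$, respectively of $e^{-E}$, for large $E$. Then $\phi(H)-\phi(H_0)$ is trace class. By the invariance principle \cite[Section XI.3]{RS}, the new pair has the same wave operators. Let $\chi$ be smooth, equal to $1$ below $\mu$ and to $0$ above $\mu_0$. Since $\chi(H)-\chi(H_0)$ is trace class,
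\[
P_0Q(t)=P_0\,\chi(H)e^{itH}Qe^{-itH}\chi(H)+\OO(1)\,.
\]
The first term on the right is the same for both pairs. So \eqref{to commutator} changes only by $\OO(\Lip(g))$, and from now on we assume
\[
H=H_0+V\,,\qquad V=G\mathsf vG\,,\qquad G\coloneqq|V|^{1/2}\text{ Hilbert--Schmidt}\,,\qquad\mathsf v\coloneqq\operatorname{sgn}(V)\,.
\]

A direct summand on which $V$ vanishes does not contribute to $[P_0,Q(t)]$. By the spectral theorem we may add such a summand, which need not be bounded below, and arrange that
\begin{equation}\label{representation}
\mathcal H=\Lp^2(\R;\mathfrak h)\oplus\mathcal H_{\mathrm s}\,.
\end{equation}
On the first summand, $H_0$ is multiplication by the variable $E$ and $Q$ is a constant projection $\q$ of the separable Hilbert space $\mathfrak h$. On $\mathcal H_{\mathrm s}$, the spectrum of $H_0$ is singular. Operators on $\Lp^2(\R;\mathfrak h)=\Lp^2(\R)\otimes\mathfrak h$ are extended by zero. Once $\mu$ is fixed, we shift it to $0$ in all proofs.

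\section{Preliminary asymptotic results on the sine kernel}

This section deals with the scalar model. For $\psi\in\Lp^2(\R)$ let $\hat\psi(s)\coloneqq(2\pi)^{-1/2}\int e^{-isE}\psi(E)\,\dd E$. The variable $s$ will be the time at which a wave packet meets the junction. Let $\Theta_t$ be the projection onto the functions with $\hat\psi$ supported in $(-\infty,t]$. Then $\Theta_t=e^{itE}\Theta_0e^{-itE}$, and the projection $\K_t\coloneqq\Theta_t-\Theta_0$ has the kernel
\begin{equation}\label{sine}
\K_t(E,E')=\frac{e^{it(E-E')}-1}{2\pi i(E-E')}=e^{it(E-E')/2}\,\frac{\sin(t(E-E')/2)}{\pi(E-E')}\,.
\end{equation}
The following estimates for truncated Wiener--Hopf operators are of a standard type. They are proved in Appendix~\ref{sec WH}.

\begin{lemma}\label{WH}
Let $a$ be a matrix-valued Schwartz function, $\ell\ge1$, and let $g$ be Lipschitz with $g(0)=0$. Then $a\K_\ell$ is trace class, $\|[a,\Theta_t]\|_1\le C$ for all $t$, and
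\begin{equation}\label{WH eq}
\Big|\tr g(|\K_\ell a\K_\ell|)-\frac\ell{2\pi}\int\tr g(|a(E)|)\,\dd E\Big|\le C\Lip(g)\,.
\end{equation}
Moreover, $\|[a1_{(0,1]},\K_\ell]\|_1\le C\ln(2\ell)$, and \eqref{WH eq} holds for $a1_{(0,1]}$ with $C\ln(2\ell)$ in place of $C$. The constants are uniform for $a$ in bounded sets of the Schwartz space.
\end{lemma}

Note that $\|[a,\Theta_t]\|_1$ does not change if $a$ is translated or dilated.

To resolve the jump at the Fermi energy into scales, we set
\[
u(E)\coloneqq\frac12-\frac{\arctan(E)}\pi\,,\qquad r(E)\coloneqq1_{(-\infty,0]}(E)-u(E)\,,
\]
so that $r(E)=-\arctan(1/E)/\pi$ for $E\ne0$. For $0<\eta\le1$ we have
\begin{equation}\label{scales}
1_{(-\infty,0]}(E)=u(E)+d_\eta(E)+r(E/\eta)\,,\qquad d_\eta(E)\coloneqq-\frac1{2\pi}\int_{\eta<|y|<1}\frac{\dd y}{E-iy}\,.
\end{equation}
The wave packets on the scale $|y|$ are the unit vectors $e_y(E)\coloneqq\sqrt{|y|/\pi}\,(E-iy)^{-1}$. For $y>0$,
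\begin{equation}\label{packets}
\hat e_y(s)=i\sqrt{2y}\,e^{ys}\,1_{s<0}\,,\qquad\hat e_{-y}(s)=-i\sqrt{2y}\,e^{-ys}\,1_{s>0}\,.
\end{equation}
Thus $e_y$ is outgoing and $e_{-y}$ is incoming. From \eqref{sine} we read off
\begin{equation}\label{model resolvent}
[(E-iy)^{-1},\K_t]=\frac i{2|y|}\Big(e^{itE}|e_y\rangle\langle e_{-y}|e^{-itE}-|e_y\rangle\langle e_{-y}|\Big)\,,
\end{equation}
and integration gives
\begin{equation}\label{model}
[d_\eta,\K_t]=i\big(N_\eta-e^{itE}N_\eta e^{-itE}\big)\,,
\end{equation}
where
\[
N_\eta\coloneqq\mathcal C_\eta+\mathcal C_\eta^*\,,\qquad\mathcal C_\eta\coloneqq\frac1{4\pi}\int_\eta^1|e_y\rangle\langle e_{-y}|\,\frac{\dd y}y=\Theta_0\,\mathcal C_\eta\,\Theta_0^\perp\,.
\]
The next statement is a form of the Landau--Widom asymptotics with a bounded remainder. As in \cite{LW}, the proof passes to a logarithmic variable.

\begin{proposition}\label{LW prop}
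Let $B$ be a trace-class operator whose non-zero singular values are numbers $\sqrt{T_j}\le1$, each occurring twice. For $f\in\Fl$, $0<\eta\le1$ and $t\ge1/\eta$,
\begin{align}
\tr g(|\mathcal C_\eta\otimes B|)&=2\sum_j\mathsf I_{T_j}(f)\ln(1/\eta)+\OO(\Lip(g)\|B\|_1)\,,\label{LW1}\\
\tfrac12\tr g(|[d_\eta,\K_t]\otimes B|)&=4\sum_j\mathsf I_{T_j}(f)\ln(1/\eta)+\OO(\Lip(g)\|B\|_1)\,.\label{LW2}
\end{align}
\end{proposition}

\begin{proof}
Since $e_{-y}(E)=-e_y(-E)$, the operator $\mathcal C_\eta$ is the product of $\frac1{4\pi}\int_\eta^1|e_y\rangle\langle e_y|\,\dd y/y\ge0$ and a fixed unitary. Its non-zero singular values are therefore the eigenvalues of the Gram operator with kernel $\langle e_y,e_{y'}\rangle/(4\pi)$. In the variable $x=\ln(y)$, this is the convolution with
\begin{equation}\label{sech}
k(x)\coloneqq\frac1{4\pi\cosh(x/2)}
\end{equation}
on an interval of length $\ell=\ln(1/\eta)$. Its symbol is $1/(2\cosh(\pi\xi))$. Lemma~\ref{WH}, applied to $g(\sqrt T\,\cdot\,)$, yields
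\[
\tr g(\sqrt T|\mathcal C_\eta|)=\frac\ell{2\pi}\int g\Big(\frac{\sqrt T}{2\cosh(\pi\xi)}\Big)\dd\xi+\OO(\sqrt T\Lip(g))\,.
\]
For $\ell<1$ this is trivial. The substitution $\lambda=1/(1+e^{2\pi\xi})$ turns the main term into $\ell\,\mathsf I_T(f)$, and summation gives \eqref{LW1}.

By \eqref{packets}, both $\|\Theta_{t/2}^\perp e_{\pm y}\|$ and $\|\Theta_{t/2}e^{itE}e_{\pm y}\|$ are at most $e^{-ty/2}$, and $\int_{1/t}^\infty e^{-ty/2}\,\dd y/y$ is a constant. Up to $\OO(1)$, the two terms in \eqref{model} thus act on the orthogonal ranges of $\Theta_{t/2}$ and $\Theta_{t/2}^\perp$. Each term has the singular values of $\mathcal C_\eta$, doubled. Now \eqref{LW2} follows from \eqref{Mirsky} and \eqref{LW1}.
\end{proof}

\section{On wave packets near the Fermi energy}

Let $\Omega(t)\coloneqq e^{itH}e^{-itH_0}$. By the Kato--Rosenblum theorem \cite[Section XI.3]{RS}, the strong limits $\Omega_\pm=\Omega(\pm\infty)$ exist on $\Lp^2(\R;\mathfrak h)$ and map it isometrically onto the absolutely continuous subspace of $H$. The operator $S\coloneqq\Omega_+^*\Omega_-$ is multiplication by a unitary scattering matrix $S(E)$.

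As $G$ is Hilbert--Schmidt, there are square-integrable functions $Z_0(E)$ and $Z(E)$, with values in the Hilbert--Schmidt operators from $\mathcal H$ to $\mathfrak h$, such that
\[
G\psi=\int Z_0(E)^*\psi(E)\,\dd E\,,\qquad G\Omega_-\psi=\int Z(E)^*\psi(E)\,\dd E\,,\qquad\psi\in\Lp^2(\R;\mathfrak h)\,.
\]
Let $\psi,\psi'\in\Lp^2(\R;\mathfrak h)$ be bounded functions. The derivative of $\langle\Omega(s)\psi',\Omega_-\psi\rangle$ in $s$ is $-i\langle Ge^{-isH_0}\psi',\mathsf vG\Omega_-e^{-isH_0}\psi\rangle$. Plancherel's theorem thus gives, for $-\infty\le t_1<t_2\le\infty$,
\begin{equation}\label{Cook}
\langle(\Omega(t_2)-\Omega(t_1))\psi',\Omega_-\psi\rangle=-2\pi i\,\langle Z_0^*\psi',(\Theta_{t_2}-\Theta_{t_1})\mathsf vZ^*\psi\rangle\,.
\end{equation}
On the whole line this is the familiar formula
\begin{equation}\label{S formula}
S(E)=1-2\pi i\,Z_0(E)\mathsf vZ(E)^*\,.
\end{equation}

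The \emph{transmission eigenvalues} $T_j(E)$ are the non-zero eigenvalues of $\mathsf T\coloneqq\q S(E)^*\q^\perp S(E)\q$. The operator $\mathsf T'\coloneqq\q^\perp S(E)^*\q S(E)\q^\perp$ has the same ones. Indeed, $\rho\coloneqq\q S(E)\q$ has index zero on the range of $\q$, so $\q-\rho^*\rho$ and $\q-\rho\rho^*$ are unitarily equivalent. We define
\[
B(E)\coloneqq S(E)^*\q S(E)-\q\,,\qquad\mathsf A_E(f)\coloneqq\sum_j\mathsf I_{T_j(E)}(f)\,.
\]
By \eqref{S formula}, $B=B(E)$ is trace class. Being a difference of two projections, it satisfies
\begin{equation}\label{B algebra}
\q B\q=-\mathsf T\,,\qquad\q^\perp B\q^\perp=\mathsf T'\,,\qquad B^2=\mathsf T+\mathsf T'\,.
\end{equation}
So Proposition~\ref{LW prop} applies to it.

Let $\nu_{\mathrm s}$ be the singular part of the finite measure $I\mapsto\tr G(1_I(H_0)+1_I(H))G$.

\begin{definition}
For $y>0$, define $\varepsilon(y)\ge0$ by
\[
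\varepsilon(y)^2\coloneqq\int|e_y(E-\mu)|^2\Big[\big(\|Z_0(E)-Z_0(\mu)\|_2^2+\|Z(E)-Z(\mu)\|_2^2\big)\dd E+\dd\nu_{\mathrm s}(E)\Big]\,.
\]
We call $\mu$ \emph{regular} if $\varepsilon(y)\to0$ as $y\to0$, for some choice of the representation \eqref{representation}. In this case,
\[
\mathcal E(t)\coloneqq1+\int_{1/t}^1\varepsilon(y)^{1/2}\,\frac{\dd y}y=o(\ln(t))\,.
\]
\end{definition}

Since $|e_y|^2$ is the Poisson kernel, almost every $\mu$ is regular by Lebesgue's differentiation theorem. At a regular energy we define $S_\mu\coloneqq S(\mu)$ by \eqref{S formula} and set $B_\mu\coloneqq B(\mu)$. The operator $S_\mu$ is a norm limit of unitaries $S(E)$ and hence unitary.

Let $\e_y\colon\mathfrak h\to\mathcal H$ be the isometry $\xi\mapsto e_y\otimes\xi$. The next lemma says that an incoming packet is scattered exactly once, however long we wait.

\begin{lemma}\label{packet lemma}
Let $\mu=0$ be regular, $0<y\le1$ and $t\ge0$. Write $\approx$ for equality up to $C(\varepsilon(y)^{1/2}+e^{-ty/2})$ in operator norm. Then
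\begin{equation}\label{dynamics}
\begin{aligned}
e^{-itH}\e_y&\approx e^{-itH_0}\e_y\,,&\qquad e^{-itH}\e_{-y}&\approx e^{-itH_0}\e_{-y}S_\mu\,,\\
e^{itH}\e_{-y}&\approx e^{itH_0}\e_{-y}\,,&e^{itH}\e_y&\approx e^{itH_0}\e_yS_\mu^*\,.
\end{aligned}
\end{equation}
Furthermore, $\Delta_y\coloneqq(H_0-iy)^{-1}-(H-iy)^{-1}$ satisfies
\begin{equation}\label{Delta}
\Big\|y\Delta_y-\frac i2\,\e_y(S_\mu-1)\e_{-y}^*\Big\|_1\le C\varepsilon(y)^{1/2}\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi=\e_{\pm y}\xi$ with $\|\xi\|=1$. Since $\Omega_+$ and $\Omega(t)$ are isometric and $\Omega_+=\Omega_-S^*$, formula \eqref{Cook} gives
\begin{align*}
\|(\Omega_+-1)e^{-itH_0}\psi\|^2&=\|(\Omega_+-\Omega(t))\psi\|^2=2\operatorname{Re}\langle(\Omega_+-\Omega(t))\psi,\Omega_+\psi\rangle\\
&\le4\pi\,\|\Theta_t^\perp Z_0^*\psi\|\,\|Z^*S^*\psi\|\,.
\end{align*}
The last factor is at most $\|Z(0)\|_2+\varepsilon(y)\le C$. The function $Z_0^*\psi$ differs from $e_{\pm y}\otimes Z_0(0)^*\xi$ by at most $\varepsilon(y)$ in $\Lp^2$. We use \eqref{packets}, argue in the same way for $\Omega_-$, and obtain
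\begin{equation}\label{Rosenblum}
\begin{aligned}
\|(\Omega_\pm-1)e^{\mp itH_0}\e_{\pm y}\|^2&\le C\varepsilon(y)\,,\\
\|(\Omega_\pm-1)e^{\mp itH_0}\e_{\mp y}\|^2&\le C(\varepsilon(y)+e^{-ty})\,.
\end{aligned}
\end{equation}

Formula \eqref{S formula} and the trivial bound $\|S(E)-S_\mu\|\le2$ imply
\[
\|S(E)-S_\mu\|\le C\big(\|Z_0(E)-Z_0(0)\|_2+\|Z(E)-Z(0)\|_2\big)\,.
\]
Hence $S\e_{\pm y}\approx\e_{\pm y}S_\mu$, and likewise for $S^*$. With the first line of \eqref{Rosenblum} at time $0$ and the second line at time $t$, we get
\[
e^{-itH}\e_{-y}\approx e^{-itH}\Omega_-\e_{-y}=\Omega_+e^{-itH_0}S\e_{-y}\approx\Omega_+e^{-itH_0}\e_{-y}S_\mu\approx e^{-itH_0}\e_{-y}S_\mu\,.
\]
Similarly, $e^{-itH}\e_y\approx e^{-itH}\Omega_+\e_y=\Omega_+e^{-itH_0}\e_y\approx e^{-itH_0}\e_y$. The second line of \eqref{dynamics} follows on exchanging the roles of $\Omega_+$ and $\Omega_-$.

By the definition of $\varepsilon$ and the completeness of $\Omega_-$,
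\begin{equation}\label{HS}
\|e_{\pm y}(H_0)G-\e_{\pm y}Z_0(0)\|_2\le\varepsilon(y)\,,\qquad\|e_{\pm y}(H)G-\Omega_-\e_{\pm y}Z(0)\|_2\le\varepsilon(y)\,.
\end{equation}
The resolvent identity reads $y\Delta_y=\pi\,e_y(H_0)G\,\mathsf v\,(e_{-y}(H)G)^*$. We insert \eqref{HS} and replace $\Omega_-\e_{-y}$ by $\e_{-y}$, using \eqref{Rosenblum}. This leaves $\pi\e_yZ_0(0)\mathsf vZ(0)^*\e_{-y}^*$, and \eqref{Delta} follows from \eqref{S formula}.
\end{proof}

\section{The local quench}

\begin{theorem}\label{thm quench}
Consider any junction and any regular energy $\mu$; in particular, almost every $\mu$ is allowed. For $f\in\Fl$ and $t\ge1$,
\begin{equation}\label{quench eq}
\big|\tr f(D(t))-4\mathsf A_\mu(f)\ln(t)\big|\le C\Lip(g)\,\mathcal E(t)\,.
\end{equation}
In particular, as $t\to\infty$,
\[
\tr h(D(t))=\frac13\sum_jc(T_j(\mu))\ln(t)+o(\ln(t))\,.
\]
If $H-H_0$ has finite rank, then $\tr f(D(t))=4\mathsf A_\mu(f)\ln(t)+o(\ln(t))$ for all $f\in\Fp$.
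\end{theorem}

\begin{remark}
For $f(\lambda)=\lambda(1-\lambda)$ we have $\mathsf I_T(f)=T/(4\pi^2)$. The particle number fluctuations therefore grow like $\pi^{-2}\sum_jT_j(\mu)\ln(t)$, in agreement with \cite{KL}.
\end{remark}

\subsection{Norm estimates}

Since $Q$ commutes with $H_0$, every bounded function $w$ satisfies
\begin{equation}\label{key identity}
[w(H_0),Q(t)]=[\Delta,Q(t)]-e^{itH}[\Delta,Q]e^{-itH}\,,\qquad\Delta\coloneqq w(H_0)-w(H)\,.
\end{equation}
We first dispose of the energy scales above $1$ and below $1/t$.

\begin{lemma}\label{ends}
Let $\mu=0$ be regular and $t\ge1$. If $F$ commutes with $H_0$ and $Q$, then
\begin{equation}\label{low}
\|[F,Q(t)]\|_1\le C\,\|F(1+t^2H_0^2)\|\,.
\end{equation}
Moreover, $[P_0,Q(t)]=[d_{1/t}(H_0),Q(t)]+\OO(1)$.
\end{lemma}

\begin{proof}
Let $R_0\coloneqq(tH_0-i)^{-1}$, $R\coloneqq(tH-i)^{-1}$ and $Y\coloneqq e^{-itH}-e^{-itH_0}$. By \eqref{HS} with $y=1/t$, we have $t\|R_0G\|_2\|GR\|_2\le C$. The resolvent identity and Duhamel's formula then give $R_0-R=\OO(1)$ and $R_0YR=\OO(1)$. As
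\[
R_0Y-YR=(R_0-R)e^{-itH}-e^{-itH_0}(R_0-R)\,,
\]
we conclude that $R_0^2Y=\OO(1)$. The same holds for $Y^*$. This bounds $[F,e^{-itH}]=[F,Y]$ and $[F,e^{itH}]=[F,Y^*]$, and \eqref{low} follows.

For the second claim we use \eqref{scales} with $\eta=1/t$. The function $r(E)+1/(\pi(E-i))$ is bounded by $C/(1+E^2)$, so \eqref{low} applies to it. The remaining terms, $u(H_0)$ and $R_0/\pi$, contribute $\OO(1)$ by \eqref{key identity}.
\end{proof}

For couplings of finite rank there is a logarithmic bound at every energy.

\begin{lemma}\label{finite rank}
Let $V$ have rank $n$ and let $0<p\le1$. If $w$ is smooth on the circle $\R\cup\{\infty\}$, then
\begin{equation}\label{Cayley}
\|w(H/\eta)-w(H_0/\eta)\|_p^p\le C_{w,p}\,n\qquad\text{for all }\eta>0\,.
\end{equation}
If $H_0\ge\mu-\Lambda$ with $\Lambda>0$, before the enlargement \eqref{representation}, then
\begin{equation}\label{universal}
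\|[P_0,Q(t)]\|_p^p\le C_p\,n\ln(2+\Lambda t)\,.
\end{equation}
The constants depend neither on the junction nor on $\mu$.
\end{lemma}

\begin{proof}
Write $w=\sum_{k\in\Z}c_kz^k$ with $z(E)=(E-i)/(E+i)$. The $c_k$ decay faster than any power, and $z(H/\eta)^k-z(H_0/\eta)^k$ has norm at most $2$ and rank at most $|k|n$. This proves \eqref{Cayley}.

Choose a non-negative $w\in\mathsf C^\infty_{\mathrm c}((-\infty,0))$ with $\sum_kw(2^kE)=1$ for $E<0$. For any $\eta>0$ we have
\begin{equation}\label{dyadic}
1_{(-\infty,0]}(E)=\sum_{k_0\le k\le k_1}w(2^kE)+\rho(E)\,,\qquad E\ge-\Lambda\,,
\end{equation}
with $\OO(\ln(2+\Lambda/\eta))$ summands and $0\le\rho\le1_{[-\eta,0]}$. Take $\eta=1/t$. By \eqref{key identity} and \eqref{Cayley}, each summand contributes at most $C_pn$ to the left-hand side of \eqref{universal}.

Let $\chi\in\mathsf C^\infty_{\mathrm c}(\R)$ equal $1$ on $[-1,0]$ and set $\tilde\chi(E)\coloneqq\chi(E)e^{-iE}$. With $Y$ as in the previous proof,
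\[
\chi(tH_0)Y=(\chi(tH_0)-\chi(tH))e^{-itH}+\tilde\chi(tH)-\tilde\chi(tH_0)\,.
\]
So \eqref{Cayley} gives $\|\rho(H_0)Y\|_p^p\le C_pn$, and likewise for $Y^*$. Hence $\rho(H_0)$ also contributes at most $C_pn$.
\end{proof}

\subsection{Sine-kernel asymptotics and proof of Theorem~\ref{thm quench}}

\begin{theorem}\label{thm sine}
Let $\mu=0$ be regular. For $0<|y|\le1$ and $t\ge0$,
\begin{equation}\label{sine resolvent}
\big\|[(H_0-iy)^{-1},\,Q(t)-\K_t\otimes B_\mu]\big\|_1\le\frac C{|y|}\big(\varepsilon(|y|)^{1/2}+e^{-t|y|/2}\big)\,.
\end{equation}
Consequently, for $1/t\le\eta\le1$,
\begin{equation}\label{sine global}
\big\|[d_\eta(H_0),Q(t)]-[d_\eta,\K_t]\otimes B_\mu\big\|_1\le C\,\mathcal E(1/\eta)\,.
\end{equation}
\end{theorem}

\begin{proof}
By taking adjoints we may assume $y>0$. The first line of \eqref{dynamics} implies
\[
Q(t)\e_y\approx\e_y\q\,,\qquad Q(t)\e_{-y}\approx\e_{-y}S_\mu^*\q S_\mu\,.
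\]
We combine this and the second line of \eqref{dynamics} with \eqref{Delta}. Since $S_\mu-1$ is trace class, the following relations hold with the error measured in trace norm:
\begin{align*}
y[\Delta_y,Q(t)]&\approx\tfrac i2\,\e_y\big((S_\mu-1)S_\mu^*\q S_\mu-\q(S_\mu-1)\big)\e_{-y}^*=-\tfrac i2\,\e_yB_\mu\e_{-y}^*\,,\\
y\,e^{itH}[\Delta_y,Q]e^{-itH}&\approx\tfrac i2\,e^{itH_0}\e_yS_\mu^*[S_\mu,\q]\e_{-y}^*e^{-itH_0}=-\tfrac i2\,e^{itH_0}\e_yB_\mu\e_{-y}^*e^{-itH_0}\,.
\end{align*}
By \eqref{key identity}, the difference of the left-hand sides is $y[(H_0-iy)^{-1},Q(t)]$. By \eqref{model resolvent}, the difference of the right-hand sides is $y[(E-iy)^{-1},\K_t]\otimes B_\mu$. This proves \eqref{sine resolvent}, and integration over $y$ gives \eqref{sine global}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm quench}]
Lemma~\ref{ends} and Theorem~\ref{thm sine} show that $[P_0,Q(t)]$ differs from $[d_{1/t},\K_t]\otimes B_\mu$ by at most $C\mathcal E(t)$ in trace norm. Thus \eqref{quench eq} follows from \eqref{to commutator}, \eqref{Mirsky} and \eqref{LW2}.

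Now let $V$ have finite rank and $|g(s)|\le Cs^\gamma$. Fix $0<p<\min\{\gamma,1\}$. The function $g(s)/s^p$ is continuous and vanishes at $0$. So for every $\delta>0$ there is a Lipschitz function $g_\delta$ with $|g(s)-g_\delta(s)|\le\delta s^p$. Replacing $g$ by $g_\delta$ changes the trace by at most $C\delta\ln(2+t)$, by \eqref{universal}. It changes $\mathsf A_\mu(f)$ by at most $C\delta$, since there are only finitely many $T_j$. We let $t\to\infty$ and then $\delta\to0$.
\end{proof}

\section{The ground state}

Let $H$ be any bounded self-adjoint operator on $\ell^2(\Z;\mathbb C^n)$ whose blocks $H(x,x')$ vanish for $|x-x'|>1$. Define $Q$, $H_0$, $H_L$ and $D_L$ as for the chain \eqref{chain}. This covers strips, hopping of finite range and star graphs, where any group of wires may serve as the subsystem.

\begin{theorem}\label{thm static}
For almost every $\mu$ and all $f\in\Fp$, as $L\to\infty$,
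\[
\tr f(D_L)=2\mathsf A_\mu(f)\ln(L)+o(\ln(L))\,.
\]
For $f\in\Fl$ the remainder is $\OO(1)$ at every regular $\mu$ for which the function $\mathcal E$ and the number of eigenvalues of $H_L$ in $[\mu-1/L,\mu+1/L]$ are bounded.
\end{theorem}

\begin{proof}
Let $\mu=0$ be regular, $L\ge2$ and $P_L\coloneqq1(H_L\le0)$. Let $0<\eta\le1/L$, and denote by $N$ the rank of $\Pi\coloneqq1(|H_L|\le\eta)$. We first show that
\begin{equation}\label{static bound}
\big|\tr f(D_L)-2\mathsf A_\mu(f)\ln(L)\big|\le C\Lip(g)\Big(\mathcal E(L)+N+\ln\frac1{\eta L}\Big)\,.
\end{equation}

Write $R\coloneqq(H-iy)^{-1}$ and $R_L\coloneqq(H_L-iy)^{-1}$, the latter extended by zero. The commutator $J\coloneqq[H,Q]=[H_L,Q]$ has rank at most $2n$, and $[R_L,Q]=-R_LJR_L$. Hence
\begin{equation}\label{rank bound}
\|[R_L,Q]\|_1\le4n/|y|\,,\qquad\|[R,Q]\|_1\le4n/|y|\,.
\end{equation}
We decompose $P_L$ by \eqref{scales}. The term $[u(H_L),Q]$ is $\OO(1)$, because $H_L-V$ commutes with $Q$. Up to an operator of trace norm at most $4N$, the term $[r(H_L/\eta),Q]$ equals
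\[
-\frac1{2\pi}\int_{-\eta}^\eta\Pi^\perp[R_L,Q]\Pi^\perp\,\dd y\,.
\]
The integrand has rank at most $2n$ and norm at most $2/\eta$, so the integral is $\OO(1)$. By \eqref{rank bound}, the scales $\eta<|y|<1/L$ contribute at most $C\ln(1/(\eta L))$.

On the scales $|y|\ge1/L$ we pass to the infinite system. The cut-off $\theta(x)\coloneqq\min\{1,(2-2|x|/L)_+\}$ satisfies $\theta J=J$, $H_L\theta=H\theta$ and $\|[\theta,H]\|\le C/L$. From $R_L\theta-\theta R=R_L[\theta,H]R$ and $R\theta-\theta R=R[\theta,H]R$ we get
\[
R_LJ=(1+Y)RJ\,,\qquad Y\coloneqq(R_L-R)[\theta,H]\,,\qquad\|Y\|\le\frac C{|y|L}\,.
\]
By taking adjoints, $JR_L=JR(1+Y')$ with the same bound on $Y'$. Thus $[R_L,Q]=(1+Y)[R,Q](1+Y')$, and \eqref{rank bound} gives $\|[R_L-R,Q]\|_1\le C/(y^2L)$. The integral of this over $|y|\ge1/L$ is bounded.

For $y>0$ we have $[R,Q]=-[\Delta_y,Q]$. By \eqref{Delta}, this equals $\frac i{2y}\e_yS_\mu B_\mu\e_{-y}^*$ up to $C\varepsilon(y)^{1/2}/y$ in trace norm. Negative $y$ follow by taking adjoints. Altogether, with $X\coloneqq\mathcal C_{1/L}\otimes S_\mu B_\mu$,
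\[
\|[P_L,Q]+i(X+X^*)\|_1\le C\Big(\mathcal E(L)+N+\ln\frac1{\eta L}\Big)\,.
\]
Since $X=\Theta_0X\Theta_0^\perp$, the operator $X+X^*$ has the singular values of $\mathcal C_{1/L}\otimes B_\mu$, doubled. So \eqref{static bound} follows from \eqref{Mirsky} and \eqref{LW1}. The choice $\eta=1/L$ proves the second claim of the theorem.

For the first claim, let $\eta_k\coloneqq2^{-k}k^{-2}$. The set of energies within distance $\eta_k$ of the spectrum of $H_{2^k}$ has measure $\OO(k^{-2})$. By the Borel--Cantelli lemma, almost every $\mu$ lies outside this set for all large $k$. For $2^{k-1}<L\le2^k$, the matrix $H_L$ is a direct summand of a perturbation of $H_{2^k}$ of rank at most $4n$. Hence $N\le4n$ for $\eta=\eta_k$, and the right-hand side of \eqref{static bound} is $\OO(\mathcal E(L)+\ln\ln(L))=o(\ln(L))$.

Finally, we use \eqref{dyadic} with the same $\eta$. The operator $\rho(H_L)$ has rank at most $N$, and \eqref{Cayley} applies to the pair $H_L$, $H_L-V$. This gives $\|[P_L,Q]\|_p^p\le C_p\ln(L)$, and we pass from $\Fl$ to $\Fp$ as in the proof of Theorem~\ref{thm quench}.
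\end{proof}

\section{Smooth junctions: Overview}

\begin{definition}
A junction is \emph{smooth} on an open interval $\mathcal I$ if $V$ has finite rank, $\nu_{\mathrm s}(\mathcal I)=0$, and the representation \eqref{representation} can be chosen so that $Z_0$ and $Z$ are $\mathsf C^\infty$ on $\mathcal I$, with ranges in a fixed finite-dimensional $\q$-invariant subspace of $\mathfrak h$.
\end{definition}

A criterion is given in Appendix~\ref{sec examples}. At every $\mu\in\mathcal I$ we have $\varepsilon(y)^2=\OO(y)$. So $\mu$ is regular, and $\mathcal E$ is bounded. On $\mathcal I$, the functions $Z_0$, $Z$, $S-1$ and $B$ are smooth with values in finite matrices.

\begin{theorem}\label{thm constant}
Let the junction be smooth near $\mu$ and let $\nu_{\mathrm s}=0$. Then, for every $f\in\Fd$, the difference $\tr f(D(t))-4\mathsf A_\mu(f)\ln(t)$ converges as $t\to\infty$.
\end{theorem}

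Next we raise the Fermi energy of the subsystem $Q$ by a bias $b\ge0$. Let $D_b(t)$ be defined like $D(t)$, with $P_0$ replaced by
\[
P_b\coloneqq P_0+Q\,1(\mu<H_0\le\mu+b)\,.
\]
We need a second coefficient,
\[
\mathsf U_E(f)\coloneqq\sum_j\mathsf I\big(\lambda\mapsto f(\lambda T_j(E))-\lambda f(T_j(E))\big)\,.
\]

\begin{theorem}\label{thm bias}
Let the junction be smooth on $\mathcal I\supset[\mu,\mu+b_0]$ and let $f\in\Fd$. The following holds as $t\to\infty$, uniformly in $b\in[0,b_0]$. If $bt\le1$, then $\tr f(D_b(t))=4\mathsf A_\mu(f)\ln(t)+\OO(1)$. If $bt\ge1$, then
\begin{align*}
\tr f(D_b(t))&=\frac t{2\pi}\int_\mu^{\mu+b}\sum_jf(T_j(E))\,\dd E+4\mathsf A_\mu(f)\ln(1/b)\\
&\quad+2\big(\mathsf U_\mu(f)+\mathsf U_{\mu+b}(f)\big)\ln(bt)+o(\ln(t))\,.
\end{align*}
For polynomials $f$, the last remainder is $\OO(1)$.
\end{theorem}

\begin{remark}
The linear term is the known entropy production rate of a biased contact \cite{KL,EP12}. A crossover of this kind was derived in \cite{MA} for the counting statistics of an energy-independent scatterer. If there is a single channel with $T=1$, the two logarithms add up to $4\mathsf I(f)\ln(t)$ and the bias drops out.
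\end{remark}

\section{Smooth junctions: Proofs of Theorems~\ref{thm constant} and \ref{thm bias}}

\subsection{The sine kernel on an energy interval}

The singular spectral subspaces of $H_0$ and $H$ belonging to $\mathcal I$ are annihilated by $V$. Hence they coincide and reduce $H_0$, $H$ and $Q$, and we discard them. We write $X_t\equiv Y_t$ if $X_t-Y_t=\OO(1)$ for $t\ge0$.

If $\nu_{\mathrm s}=0$, we discard all singular spectrum, so that $\Omega_\pm$ are unitary, and we keep track of the error terms. Let $\mathfrak A$ be the algebra of bounded families $A_t$ such that $A_t$ and $e^{-itH_0}A_te^{itH_0}$ converge strongly, together with their adjoints, as $t\to\infty$. It contains $\Omega(t)$, $\Omega_-$, $e^{itH_0}\Omega_-e^{-itH_0}$, $\Theta_0$, $\Theta_t$ and all bounded operators that commute with $H_0$. Let $\mathfrak J$ consist of the families
\[
K+e^{itH_0}K'e^{-itH_0}+o(1)\,,
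\]
where $K$ and $K'$ are fixed trace-class operators and $o(1)$ refers to the trace norm. Since $e^{itH_0}\to0$ weakly, $\mathfrak J$ is contained in $\mathfrak A$. A strongly convergent family times a trace-class operator converges in trace norm, so $\mathfrak J$ is a two-sided ideal. The trace of each of its elements converges.

\begin{lemma}\label{smooth lemma}
For real $\chi\in\mathsf C^\infty_{\mathrm c}(\mathcal I)$,
\begin{equation}\label{smooth eq}
(Q(t)-Q)\chi(H_0)\equiv\K_tB\chi\,.
\end{equation}
If $\nu_{\mathrm s}=0$, the difference of the two sides belongs to $\mathfrak J$.
\end{lemma}

\begin{proof}
Let $\chi_1\in\mathsf C^\infty_{\mathrm c}(\mathcal I)$ be real and equal to $1$ on the support of $\chi$. Then $\Omega_-\chi=\chi_1(H)\Omega_-\chi\equiv\chi_1\Omega_-\chi$. Formula \eqref{Cook} with $t_1=-\infty$ and $t_2=0$ says that
\[
\chi_1(\Omega_--1)\chi=-2\pi i\,\chi_1Z_0\mathsf v\,\Theta_0\,Z^*\chi\,.
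\]
By Lemma~\ref{WH}, we may commute $\Theta_0$ and $\Theta_t$ with smooth, compactly supported matrix functions. With \eqref{S formula} we obtain
\[
\Omega_-\chi\equiv(1+\Theta_0(S-1))\chi\,.
\]
Formulas of this type, with compact remainders, are known in scattering theory, see \cite{IR}. We apply it to $\chi$ and $\chi_1$ and use $\Theta_t\Theta_0=\Theta_0$. This gives
\begin{align*}
\Omega(t)^*\chi(H_0)\equiv\Omega(t)^*\chi(H)&=\big(e^{itH_0}\Omega_-\chi e^{-itH_0}\big)(\Omega_-\chi_1)^*\\
&\equiv(1+\Theta_t(S-1))\,\chi\,(1+(S^*-1)\Theta_0)\equiv(1+\K_t(S-1))\chi\,.
\end{align*}
Since $Q(t)=\Omega(t)Q\Omega(t)^*$, and $[\chi_1(H_0),Q(t)]\equiv0$ by \eqref{key identity},
\[
Q(t)\chi\equiv\chi_1(1+(S^*-1)\K_t)\,\q\,(1+\K_t(S-1))\chi\equiv(\q+\K_tB)\chi\,.
\]

Every term we dropped contains a fixed trace-class operator, possibly conjugated by $e^{itH_0}$ or by $e^{itH}=\Omega(t)e^{itH_0}$. If $\nu_{\mathrm s}=0$, its other factors lie in $\mathfrak A$. This proves the last claim.
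\end{proof}

\subsection{Proof of Theorem~\ref{thm constant}}

By \eqref{quench eq}, the difference in question is at most $C\Lip(g)$. So it suffices to treat $g(s)=s^{2m}$.

Let $\chi\in\mathsf C^\infty_{\mathrm c}(\mathcal I)$ equal $1$ near $0$. The function $1_{(-\infty,0]}-r\chi$ is smooth with compactly supported derivative. By \eqref{key identity}, its contribution to $[P_0,Q(t)]$ lies in $\mathfrak J$. By Lemma~\ref{smooth lemma} and its adjoint, $[r\chi,Q(t)]=[r\chi B,\K_t]$ modulo $\mathfrak J$.

The function $a\coloneqq r\chi B-rB_\mu$ satisfies $|E|^j\|a^{(j)}(E)\|\le C_j\min\{|E|,|E|^{-1}\}$ for all $j$ and $E\ne0$. A dyadic decomposition and Lemma~\ref{WH} show that $[a,\Theta_0]$ is trace class, so that $[a,\K_t]\in\mathfrak J$. We conclude that
\[
[P_0,Q(t)]-[r,\K_t]\otimes B_\mu\in\mathfrak J\,.
\]
Both families are skew-adjoint and lie in $\mathfrak A$. Hence
\[
\tr|[P_0,Q(t)]|^{2m}-\tr|[r,\K_t]|^{2m}\,\tr B_\mu^{2m}
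\]
converges, and we are left with a scalar problem.

We have $r(E)=r(tE)+d_{1/t}(E)$. After a dilation by $t$, formula \eqref{model} turns $[r,\K_t]$ into
\begin{equation}\label{dilated}
[r,\K_1]+iN-ie^{iE}Ne^{-iE}\,,\qquad N\coloneqq\frac1{4\pi}\int_{1<|y|<t}|e_y\rangle\langle e_{-y}|\,\frac{\dd y}{|y|}\,.
\end{equation}
The first term is trace class: $\chi\K_1$ is, and $r(1-\chi)$ can be treated like $a$. The self-adjoint operator $N$ converges strongly as $t\to\infty$, because the positive operators in the proof of Proposition~\ref{LW prop} increase with the interval and are bounded by $1/2$. By \eqref{packets}, $\Theta_{1/2}^\perp N$ and $\Theta_{1/2}e^{iE}N$ converge in trace norm, and hence so do $Ne^{\pm iE}N$.

We expand the $2m$-th power of \eqref{dilated}. Every word has a convergent trace, except for the pure powers of the second and of the third term. Therefore $\tr|[r,\K_t]|^{2m}-4\tr|\mathcal C_{1/t}|^{2m}$ converges. Finally, as in Kac's argument \cite{Kac}, we write with $k$ from \eqref{sech} and $x_0=x_{2m}=0$,
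\[
\tr|\mathcal C_{1/t}|^{2m}=\int_{\R^{2m-1}}\prod_{j=1}^{2m}k(x_j-x_{j-1})\,\Big(\ln(t)-\max_jx_j+\min_jx_j\Big)_+\,\dd x\,.
\]
By dominated convergence, this is a multiple of $\ln(t)$ plus a convergent term. The multiple is fixed by \eqref{LW1}, which completes the proof.\qed

\subsection{Proof of Theorem~\ref{thm bias}}

We choose the unit of energy so that $b_0\le1$. If $bt\le1$, then \eqref{low} applies to $P_b-P_0$ and the claim follows from Theorem~\ref{thm quench}. From now on let $\tau\coloneqq bt\ge1$. All estimates below are uniform in $b$.

\emph{Separation of the scales above $b$.} Let $\sigma\colon\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Then
\[
P_b=\sigma(H_0/b)+F\,,\qquad F\coloneqq1_{(0,b]}(H_0)\big(Q-\sigma(H_0/b)\big)\,.
\]
We have $\sigma(E/b)=u(E)+d_b(E)+(\sigma-u)(E/b)$, and $\sigma-u$ is smooth on $\R\cup\{\infty\}$. So \eqref{key identity}, \eqref{Cayley} and \eqref{sine global} give
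\begin{equation}\label{upper scales}
[\sigma(H_0/b),Q(t)]\equiv[d_b,\K_t]\otimes B_\mu\,.
\end{equation}
Lemma~\ref{smooth lemma}, with $\chi=1$ on $[0,b_0]$, gives $[F,Q(t)]\equiv FB\K_t-\K_tBF$.

We pass to the variable $x=E/b$, which turns $\K_t$ into $\K\coloneqq\K_\tau$. Fix a smooth $\zeta\colon\R\to[0,1]$ that equals $1$ on $W\coloneqq(0,1]$ and is supported in a sufficiently small neighbourhood of $W$. The functions $\zeta(x)B(bx)$ then form a bounded set in the Schwartz space. By Lemma~\ref{WH}, $M\coloneqq\zeta\K B\zeta$ satisfies $M\equiv\zeta^2B\K\equiv\K B\zeta^2\equiv M^*$ and $[\sigma,M]\equiv0$. Hence
\[
[F,Q(t)]\equiv[F,M]\equiv[P_b,M]\equiv X^*-X\,,\qquad X\coloneqq P_b^\perp MP_b\,.
\]

The operator $X^*-X$ lives on the energies $|E|\le2b$. Since $\|1_{|E|\le2b}\,e_y\|\le C\sqrt{b/|y|}$, the operator \eqref{upper scales} lives on the complementary energies up to $\OO(1)$. So \eqref{Mirsky} and \eqref{LW2} yield
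\begin{equation}\label{split}
\tr f(D_b(t))=4\mathsf A_\mu(f)\ln(1/b)+\tr g(|X|)+\OO(\Lip(g))\,.
\end{equation}

\emph{Polynomials.} Let $K\coloneqq1_W\K1_W$. The Landau--Widom theorem \cite{LW}, with the remainder from \cite{Widom}, states that $\tr(K^k-K)=4\,\mathsf I(\lambda^k-\lambda)\ln(\tau)+\OO(1)$ for $k\in\mathbb N$. We claim that, for smooth scalar $a$,
\begin{equation}\label{weighted LW}
\tr aK^k=\frac\tau{2\pi}\int_Wa(x)\,\dd x+2\big(a(0)+a(1)\big)\,\mathsf I(\lambda^k-\lambda)\ln(\tau)+\OO(1)\,.
\end{equation}
The diagonal of the kernel of $K^k$ is symmetric about $1/2$, so we may take $a$ symmetric. After subtracting a constant, $|a(x)|\le Cx(1-x)$ on $W$. As in \cite{PS}, positivity now reduces the error to the quadratic case. Indeed, $0\le K-K^k\le(k-1)(K-K^2)$, and so
\[
|\tr a(K-K^k)|\le C(k-1)\int_W\dd x\,x(1-x)\int_{\R\setminus W}\frac{\dd x'}{\pi^2(x-x')^2}=\frac{C(k-1)}{\pi^2}\,.
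\]
This proves \eqref{weighted LW}.

Let $g(s)=s^{2m}$ and $P(x,\lambda)\coloneqq\sigma(x)+\lambda(\q-\sigma(x))$. Then $P_b$ is multiplication by $P(x,1_W(x))$, and
\[
\tr|X|^{2m}=\tr\big(\K\,\zeta^2P_b^\perp\,\K\,\zeta^2BP_bB\big)^m\,.
\]
We expand in powers of $1_W$ and move all smooth factors to the left, keeping their order. By Lemma~\ref{WH},
\[
\tr|X|^{2m}=\tr a_0\K+\sum_{k=1}^{2m}\tr a_kK^k+\OO(1)\,,
\]
where the smooth scalar functions $a_k$ are the coefficients of the polynomial
\[
\phi(x,\lambda)=\sum_{k=0}^{2m}a_k(x)\lambda^k\coloneqq\zeta(x)^{4m}\tr\big[(1-P(x,\lambda))\,B(bx)P(x,\lambda)B(bx)\big]^m\,.
\]

For $x\notin(0,1)$ we have $\phi(x,0)=0$. Furthermore, $P(x,1)=\q$, $P(1,\lambda)=\lambda\q$ and $1-P(0,\lambda)=\lambda\q^\perp$. By \eqref{B algebra},
\[
\lambda\q B(1-\lambda\q)B\q=\lambda\mathsf T(1-\lambda\mathsf T)\,,\qquad\lambda\q^\perp B(1-\lambda\q^\perp)B\q^\perp=\lambda\mathsf T'(1-\lambda\mathsf T')\,.
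\]
Hence $\phi(x,1)=\sum_jf(T_j(bx))$ for $x\in[0,1]$, and $\phi(x,\lambda)=\sum_jf(\lambda T_j(bx))$ for $x\in\{0,1\}$. Now \eqref{weighted LW} gives
\begin{equation}\label{X asymptotics}
\tr g(|X|)=\frac\tau{2\pi}\int_0^1\sum_jf(T_j(bx))\,\dd x+2\big(\mathsf U_0(f)+\mathsf U_b(f)\big)\ln(\tau)+\OO(1)\,.
\end{equation}
Together with \eqref{split}, this is the claim for polynomials.

\emph{General test functions.} The second part of Lemma~\ref{WH} shows that $X$ differs from $\K\beta\K$ by at most $C\ln(2\tau)$ in trace norm, where $\beta\coloneqq1_W\q^\perp B\q$. By \eqref{B algebra}, the non-zero singular values of $\beta(x)$, $x\in W$, are the non-zero numbers among $\sqrt{T_j(1-T_j)}$, taken at the energy $bx$. The same lemma therefore gives
\[
\Big|\tr g(|X|)-\frac\tau{2\pi}\int_0^1\sum_jf(T_j(bx))\,\dd x\Big|\le C\Lip(g)\ln(2\tau)\,.
\]
Also $|\mathsf U_E(f)|\le C\Lip(g)$, since $|f(\lambda)-f(\lambda')|\le\Lip(g)|\lambda-\lambda'|^{1/2}$.

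Let $f\in\Fd$ and $\delta>0$. As $\|X\|\le1$, we extend $g$ to a $\mathsf C^1$-function on $[0,1]$. We split it into an even polynomial vanishing at $0$ and a function with Lipschitz constant at most $\delta$. Then \eqref{X asymptotics} holds with a remainder of at most $C_\delta+C\delta\ln(2\tau)$. Since $\tau\le t$, the remainder is $o(\ln(t))$, uniformly in $b$.\qed

\appendix

\section{Proof of Lemma~\ref{WH}}\label{sec WH}

In the variable $s$, multiplication by $a$ is the convolution with a Schwartz function $\kappa$. Its block between two unit intervals at distance $d$ has a smooth kernel and trace norm at most $C(1+d)^{-4}$. By summation, $a\K_\ell$ is trace class. Moreover, the block between two non-overlapping intervals at distance $d$, bounded or not, has trace norm at most $C(1+d)^{-2}$. Two half-lines give the bound on $[a,\Theta_t]$.

Let $a^{\mathrm{per}}$ be the operator on $\Lp^2(0,\ell)$ that acts as $a(2\pi j/\ell)$ on the Fourier mode $e^{-2\pi ijs/\ell}$. By Poisson summation, its kernel is $\sum_j\kappa(s-s'+j\ell)$. The term $j=0$ is $\K_\ell a\K_\ell$, and the other terms are blocks as above with $d=(|j|-1)\ell$. Hence
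\begin{equation}\label{periodic}
\|\K_\ell a\K_\ell-a^{\mathrm{per}}\|_1\le C\,.
\end{equation}
The sum $\tr g(|a^{\mathrm{per}}|)=\sum_j\tr g(|a(2\pi j/\ell)|)$ differs from the integral term in \eqref{WH eq} by at most the total variation of $\tr g(|a|)$, which is $\OO(\Lip(g))$. So \eqref{WH eq} follows from \eqref{Mirsky}.

For $a1_{(0,1]}$ we use a smooth dyadic partition towards the two end points. It gives $\OO(\ln(2\ell))$ smooth pieces and a bounded remainder supported within distance $C/\ell$ of $\{0,1\}$. Each piece arises from a bounded set of Schwartz functions by a translation and a dilation to a width $y\ge1/\ell$. The dilation replaces $\ell$ by $\ell y\ge1$. The translation multiplies $\kappa$ by a character, which does not affect the trace norms of the blocks. So each piece satisfies \eqref{periodic} and the commutator bound.

If $a_*$ is the remainder, then $\|a_*\K_\ell\|_1\le C$ and $\|\K_\ell a_*\|_1\le C$ by scaling, and $a_*^{\mathrm{per}}$ has bounded rank. We add up the errors and conclude as before.\qed

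\section{Examples and proof of Conjecture~\ref{conj}}\label{sec examples}

Let $V$ have finite rank. On its range, consider the matrices
\[
M_1(z)\coloneqq GQ(H_0-z)^{-1}G\,,\qquad M_2(z)\coloneqq GQ^\perp(H_0-z)^{-1}G\,,\qquad M\coloneqq M_1+M_2\,.
\]
Suppose that $M_1$ and $M_2$ extend analytically across $\mathcal I$ from the upper half-plane, that $F_j\coloneqq\operatorname{Im}M_j/\pi$ has constant rank on $\mathcal I$ for $j=1,2$, and that $\det(1+M\mathsf v)\ne0$ on $\mathcal I$. Then the junction is smooth on $\mathcal I$. Indeed, $M$ and $G(H-z)^{-1}G=(1+M\mathsf v)^{-1}M$ are continuous up to $\mathcal I$, so $\nu_{\mathrm s}(\mathcal I)=0$. The spectral theorem allows the choice $Z_0=(F_1^{1/2},F_2^{1/2})$. The Lippmann--Schwinger equation \cite{Yafaev} then reads
\begin{equation}\label{LS}
Z(E)^*=(1+M(E+i0)\mathsf v)^{-1}Z_0(E)^*\,.
\end{equation}

\begin{proof}[Proof of Conjecture~\ref{conj}]
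Let $m_\pm$ be the Weyl functions of the two half-chains, that is, the diagonal entries of $(H_0-z)^{-1}$ at the sites $1$ and $0$. For a free half-chain and $E=-2\cos(k)$, $0<k<\pi$, the boundary value is $e^{ik}$. Our $m_\pm$ arise from it by finitely many maps $m\mapsto1/(v-E-a^2m)$. They are therefore analytic across $(-2,2)$ and have positive imaginary parts there. In particular, $\det(1+M\mathsf v)=1-a_0^2m_-m_+$ does not vanish, and the junction is smooth on $(-2,2)$. By \eqref{S formula} and \eqref{LS}, there is one transmission eigenvalue,
\[
T=\frac{4a_0^2\,\operatorname{Im}m_-\operatorname{Im}m_+}{|1-a_0^2m_-m_+|^2}\,,
\]
which is the usual transmission probability.

As $\mathcal E$ is bounded, the first formula of the conjecture is \eqref{quench eq}. The matrix $H_L$ is a perturbation of bounded rank of the free chain, whose eigenvalues near $\mu$ have a spacing of order $1/L$. So the second formula follows from the second part of Theorem~\ref{thm static}.
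\end{proof}

We add three applications.

\emph{A weak link.} Let $a_0=\kappa\in(0,1]$ be the only modified coefficient. Then
\[
T(\mu)=\frac{\kappa^2(4-\mu^2)}{(1-\kappa^2)^2+\kappa^2(4-\mu^2)}\,,\qquad|\mu|<2\,.
\]
The spectra of $H_0$ and $H$ lie in $[-2,2]$, and $\pm2$ are not eigenvalues. Hence $\nu_{\mathrm s}=0$, and Theorem~\ref{thm constant} gives $\tr h(D(t))=\frac13c(T(\mu))\ln(t)+\mathrm{const}+o(1)$. For $\kappa=1$ this is the formula of Calabrese and Cardy.

\emph{A planar contact.} Join two halves of $\Z^d$, $d\ge2$, by bonds of strength $\kappa$. A Fourier transform along the interface gives copies of the previous example at the Fermi energies $\mu(k)=\mu+2\sum_{i<d}\cos(k_i)$, and the EE per unit area is their average over $k$. By \eqref{universal}, dominated convergence applies. For every $\mu$, the EE per unit area therefore equals
\[
\frac{\ln(t)}3\int_{[0,2\pi]^{d-1}}c\big(T(\mu(k))\big)\,\frac{\dd k}{(2\pi)^{d-1}}+o(\ln(t))\,,
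\]
where $T=0$ outside $(-2,2)$.

\emph{An aperture.} Let $H_0$ be the Laplacian on $\R^d$ with a Dirichlet wall along a hyperplane, and let $H$ arise by opening a bounded hole in the wall. Then $e^{-H}-e^{-H_0}$ is trace class \cite{Stollmann}, and Theorem~\ref{thm quench} applies.

\section{Concluding remarks}\label{sec conclusion}

\begin{enumerate}
\item For general junctions we exclude a null set of Fermi energies. At such an energy we only have the upper bound \eqref{universal}, and only for couplings of finite rank.

\item R\'enyi indices $\alpha<1/2$ are covered to leading order, for couplings of finite rank and without bias. A bounded remainder would require Theorem~\ref{thm sine} in a Schatten quasi-norm.

\item We do not evaluate the limit in Theorem~\ref{thm constant}. If $H$ has bound states, we expect the bounded remainder to oscillate in general, but we have not proved this. For the ground state we show only that the remainder is bounded.

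\item The particles do not interact. The prediction of \cite{CC} also concerns interacting critical chains, and our method says nothing about them.
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{ABGK} J.~E. Avron, S.~Bachmann, G.~M. Graf and I.~Klich. Fredholm determinants and the statistics of charge transport. \emph{Commun. Math. Phys.} 280 (2008), 807--829.
\bibitem{CC} P.~Calabrese and J.~Cardy. Entanglement and correlation functions following a local quench: a conformal field theory approach. \emph{J. Stat. Mech.} (2007), P10004.
\bibitem{CMV} P.~Calabrese, M.~Mintchev and E.~Vicari. Entanglement entropy of quantum wire junctions. \emph{J. Phys. A} 45 (2012), 105206.
\bibitem{EO} J.~Eisert and T.~J. Osborne. General entanglement scaling laws from time evolution. \emph{Phys. Rev. Lett.} 97 (2006), 150404.
\bibitem{EP07} V.~Eisler and I.~Peschel. Evolution of entanglement after a local quench. \emph{J. Stat. Mech.} (2007), P06005.
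\bibitem{EP10} V.~Eisler and I.~Peschel. Entanglement in fermionic chains with interface defects. \emph{Ann. Phys. (Berlin)} 522 (2010), 679--690.
\bibitem{EP12} V.~Eisler and I.~Peschel. On entanglement evolution across defects in critical chains. \emph{EPL} 99 (2012), 20001.
\bibitem{FP} R.~L. Frank and A.~Pushnitski. The spectral density of a product of spectral projections. \emph{J. Funct. Anal.} 268 (2015); and A.~Pushnitski. The spectral density of a difference of spectral projections. \emph{Commun. Math. Phys.} 338 (2015).
\bibitem{GKMO} M.~Gebert, H.~K\"uttler, P.~M\"uller and P.~Otte. The exponent in the orthogonality catastrophe for Fermi gases. \emph{J. Spectr. Theory} 6 (2016), 643--683.
\bibitem{GK} D.~Gioev and I.~Klich. Entanglement entropy of fermions in any dimension and the Widom conjecture. \emph{Phys. Rev. Lett.} 96 (2006), 100503.
\bibitem{ISL} F.~Igl\'oi, Zs.~Szatm\'ari and Y.-C. Lin. Entanglement entropy with localized and extended interface defects. \emph{Phys. Rev. B} 80 (2009), 024405.
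\bibitem{IR} H.~Isozaki and S.~Richard. On the wave operators for the Friedrichs--Faddeev model. \emph{Ann. Henri Poincar\'e} 13 (2012), 1469--1482.
\bibitem{Kac} M.~Kac. Toeplitz matrices, translation kernels and a related problem in probability theory. \emph{Duke Math. J.} 21 (1954), 501--509.
\bibitem{KL} I.~Klich and L.~Levitov. Quantum noise as an entanglement meter. \emph{Phys. Rev. Lett.} 102 (2009), 100502.
\bibitem{LW} H.~J. Landau and H.~Widom. Eigenvalue distribution of time and frequency limiting. \emph{J. Math. Anal. Appl.} 77 (1980), 469--481.
\bibitem{LSS} H.~Leschke, A.~V. Sobolev and W.~Spitzer. Scaling of R\'enyi entanglement entropies of the free Fermi-gas ground state: a rigorous proof. \emph{Phys. Rev. Lett.} 112 (2014), 160403.
\bibitem{MZ} P.~Ma and D.~Zheng. Widom asymptotics for spatial compressions of Schr\"odinger spectral projections. arXiv:2610.29076.
\bibitem{MS} P.~M\"uller and R.~Schulte. Stability of a Szeg\H{o}-type asymptotics. \emph{J. Math. Phys.} 64 (2023), 022101.
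\bibitem{MA} B.~A. Muzykantskii and Y.~Adamov. Scattering approach to counting statistics in quantum pumps. \emph{Phys. Rev. B} 68 (2003), 155304.
\bibitem{Ossipov} A.~Ossipov. Entanglement entropy in Fermi gases and Anderson's orthogonality catastrophe. \emph{Phys. Rev. Lett.} 113 (2014), 130402.
\bibitem{Peschel} I.~Peschel. Entanglement entropy with interface defects. \emph{J. Phys. A} 38 (2005), 4327.
\bibitem{PS} P.~Pfeiffer and W.~Spitzer. Logarithmically enhanced area-laws for fermions in vanishing magnetic fields in dimension two. arXiv:2307.01699.
\bibitem{PfSo} B.~Pfirsch and A.~V. Sobolev. Formulas of Szeg\H{o} type for the periodic Schr\"odinger operator. \emph{Commun. Math. Phys.} 358 (2018), 675--704.
\bibitem{Pu} A.~Pushnitski. The scattering matrix and the differences of spectral projections. \emph{Bull. London Math. Soc.} 40 (2008), 227--238.
\bibitem{RS} M.~Reed and B.~Simon. \emph{Methods of Modern Mathematical Physics III: Scattering Theory}. Academic Press, 1979.
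\bibitem{SS} K.~Sakai and Y.~Satoh. Entanglement through conformal interfaces. \emph{JHEP} 12 (2008), 001.
\bibitem{Simon} B.~Simon. \emph{Trace Ideals and Their Applications}, second edition. Amer. Math. Soc., 2005.
\bibitem{Stollmann} P.~Stollmann. Scattering by obstacles of finite capacity. \emph{J. Funct. Anal.} 121 (1994), 416--425.
\bibitem{Vahedi} A.~Vahedi. Infrared memory of a Majorana shutter. arXiv:2610.03133.
\bibitem{Widom} H.~Widom. On a class of integral operators with discontinuous symbol. In \emph{Toeplitz Centennial}, Birkh\"auser, 1982, 477--500.
\bibitem{Yafaev} D.~R. Yafaev. \emph{Mathematical Scattering Theory: General Theory}. Amer. Math. Soc., 1992.
\end{thebibliography}

\end{document}
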